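\documentclass[10pt,reqno]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb,float,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
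\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rank}{rank}

\title[Branched coverings of small degree]{Hartshorne's complete intersection problem for branched coverings of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The theorems of Gaffney and Lazarsfeld show that a branched covering of projective space of small degree behaves like a subvariety of small codimension. The counterpart of Hartshorne's conjecture asks whether a smooth covering of $\PP^n$ of degree $d$ is a weighted complete intersection when $n$ is large compared with $d$. This is known for $d\leq 3$.

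In this article, we answer the question affirmatively in every degree. It suffices that $n\geq 2d\log_2 d$, with no restriction on the branch divisor, and the covering may have local complete intersection singularities. The bound is optimal up to a factor of order $\log d$. The proof rests on a splitting criterion: a vector bundle on $\PP^n$ splits if it is an iterated extension of line bundles on one subvariety of dimension at least $n/2+1$, however singular. We also determine the coverings of degree four and five for $n\geq 10$ and $n\geq 12$, respectively.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be an irreducible and reduced complex projective variety of dimension $n$, and let $f:X\to\PP^n$ be a \textit{covering} of degree $d\geq 2$, that is, a finite surjective morphism. Let $S=\CC[x_0,\ldots,x_n]$, with irrelevant ideal $S_+$, and put
\[
\cA=f_*\cO_X,\qquad R_X=\bigoplus_{t\geq 0}H^0(X,f^*\cO_{\PP^n}(t)).
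\]
We call $f$ a \textit{smooth covering} if $X$ is smooth, and an \textit{lci covering} if $X$ is a local complete intersection. In both cases $f$ is flat, so $\cA$ is a vector bundle of rank $d$. A vector bundle on $\PP^n$ \textit{splits} if it is a direct sum of line bundles.

\begin{definition}
The covering $f$ is a \textit{weighted complete intersection} of type $(a_1,\ldots,a_m;b_1,\ldots,b_m)$ if there is an isomorphism of graded $S$-algebras
\[
R_X\cong S[y_1,\ldots,y_m]/(F_1,\ldots,F_m),
\]
where $\deg y_i=a_i>0$ and $F_j$ is homogeneous of degree $b_j$.
\end{definition}

In this case $X$ is cut out by $m$ equations in the total space of $\bigoplus_i\cO_{\PP^n}(a_i)$, and $d=\prod_j b_j/\prod_i a_i$. Moreover $R_X$ is Cohen--Macaulay, hence free over $S$, so $\cA$ splits.

By a classical theorem of Barth \cite{Barth}, a smooth subvariety of small codimension in projective space has the cohomology of a complete intersection in low degrees. Hartshorne \cite{Har} conjectured that a smooth $n$-fold in $\PP^N$ is in fact a complete intersection if $n>\frac23N$. This holds when the degree is small compared with the dimension \cite{BV,BEL}. The difficulty of the conjecture is that it puts no bound on the degree.

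There is a parallel theory for smooth coverings, in which $d-1$ takes the place of the codimension and the degree of the branch divisor takes the place of the degree.

\begin{itemize}
\item If $n\geq d$, then $X$ is algebraically simply connected (Gaffney--Lazarsfeld \cite{GL}).
\item The map $f^*:H^i(\PP^n,\CC)\to H^i(X,\CC)$ is bijective for $i\leq n+1-d$ (Lazarsfeld \cite{Laz}).
\end{itemize}

In this theory, Hartshorne's conjecture becomes the following question.

\begin{question}\label{question}
Is every smooth covering of $\PP^n$ of degree $d$ a weighted complete intersection, once $n$ is large in terms of $d$ alone?
\end{question}

The following results bear on it.

\begin{itemize}
\item A double covering is a hypersurface in the total space of a line bundle. The same holds for a smooth triple covering when $n\geq 4$ (Lazarsfeld \cite{Laz}; see also Fujita \cite{Fuj}).
\item Coverings of degree four and five are described by a pair of vector bundles on the base (Casnati--Ekedahl \cite{CE}, Casnati \cite{Cas}). These structure theorems do not decide whether the bundles split.
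\item The Babylonian tower theorems \cite{BV,Sato,Tyu} give the splitting of a bundle when $n$ is large in terms of its numerical invariants. For $\cA$, these include the degree $-2c_1(\cA)$ of the branch divisor, which is unbounded for fixed $d$.
\end{itemize}

As far as we know, Question~\ref{question} has been open for every $d\geq 4$, and so has the weaker question of whether $\cA$ splits. Our main result answers it for all $d$.

\begin{thmintro}[Coverings of small degree]\label{A}
Let $f:X\to\PP^n$ be an lci covering of degree $d$, for instance a smooth one. If
\[
n\geq 2d\log_2 d,
\]
then $f$ is a weighted complete intersection with $m\leq\log_2 d$. In particular, $f_*\cO_X$ splits.
\end{thmintro}

For every $d\geq 3$ the conclusion fails when $n=d$ (Example~\ref{segre}). Thus the bound is optimal up to a factor of order $\log d$. We do not know whether this factor can be removed.

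The following corollary extends Lazarsfeld's theorem to the full Lefschetz range.

\begin{corintro}\label{B}
Let $f:X\to\PP^n$ be a smooth covering of degree $d$ with $n\geq 2d\log_2d$. Then the following hold.
\begin{itemize}
\item[\textnormal{(i)}] $H^i(X,f^*\cO_{\PP^n}(t))=0$ for $0<i<n$ and all $t$.
\item[\textnormal{(ii)}] $f_*:\pi_i(X)\to\pi_i(\PP^n)$ is bijective for $i\leq n-1$.
\item[\textnormal{(iii)}] For every $N>n$, the covering $f$ is the restriction of a smooth covering of $\PP^N$.
\end{itemize}
\end{corintro}

The range in Theorem~\ref{A} is governed by the symmetries of the fibers. For $p\in\PP^n$, let $A_p=\cA\otimes\CC(p)$ be the coordinate algebra of $f^{-1}(p)$, and put
\[
\tau(f)=\max_{p\in\PP^n}\dim\Aut(A_p).
\]
For an lci covering we have $\tau(f)\leq(d-1)\log_2d$. Hence Theorem~\ref{A} is a consequence of the next statement, which also recovers the type of $f$ from a single fiber, up to the choice of a grading.

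\begin{thmintro}[The most symmetric fiber]\label{C}
Let $f:X\to\PP^n$ be an lci covering of degree $d$ with $n\geq 2\tau(f)+2$. Then $f$ is a weighted complete intersection with $m\leq\log_2d$, and
\[
R_X/S_+R_X\cong A_p
\]
for every point $p$ with $\dim\Aut(A_p)=\tau(f)$.
\end{thmintro}

To prove this, we show that such a fiber $A_p$ occurs along a closed subvariety $Z$ of codimension at most $\tau(f)$. The identity component of $\Aut(A_p)$ is solvable by a theorem of Schulze \cite{Sch}, and this makes $\cA|_Z$ an iterated extension of line bundles. We control neither the degree nor the singularities of $Z$, so we need a splitting criterion that uses only its dimension.

\begin{definition}
Let $Z\subseteq\PP^n$ be an irreducible closed subvariety of dimension $z\geq 1$, and let $h$ be the hyperplane class.
\begin{itemize}
\item[\textnormal{(i)}] The \textit{slope} of a line bundle $L$ on $Z$ is $\lambda(L)=(L\cdot h^{z-1})/\deg Z$.
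\item[\textnormal{(ii)}] A \textit{flag} of a vector bundle on $Z$ is a filtration by subbundles whose successive quotients are line bundles. The \textit{slopes} of the flag are the slopes of these quotients, taken as a multiset.
\end{itemize}
\end{definition}

\begin{thmintro}[A splitting criterion]\label{D}
Let $\cE$ be a vector bundle on $\PP^n$, and let $Z\subseteq\PP^n$ be an irreducible closed subvariety with $2\dim Z\geq n+2$. If $\cE|_Z$ has a flag with slopes $\lambda_1,\ldots,\lambda_r$, then the $\lambda_i$ are integers and $\cE\cong\bigoplus_i\cO_{\PP^n}(\lambda_i)$.
\end{thmintro}

For a linear subspace $Z$ this follows from Horrocks' criterion. Splitting criteria along subvarieties with suitable ampleness properties were given by Halic \cite{Hal}. The idea of obtaining line subbundles from a tensor whose isomorphism type is constant over the base also appears in Amerik's work on endomorphisms of projective bundles \cite{Ame}.

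In the first two degrees beyond Lazarsfeld's theorem, Theorem~\ref{C} gives a short list.

\begin{thmintro}[Degree four and five]\label{E}
Let $f:X\to\PP^n$ be an lci covering of degree $d\in\{4,5\}$ with $n\geq 2d+2$. Then $f$ is a weighted complete intersection of one of the following forms, where congruences are modulo $S_+$.
\begin{itemize}
\item[\textnormal{(1)}] Type $(a;da)$, with $F_1\equiv y_1^d$.
\item[\textnormal{(2)}] $d=4$ and type $(a,b;2a,2b)$, with $F_1\equiv y_1^2$ and $F_2\equiv y_2^2$.
\item[\textnormal{(3)}] $d=5$ and type $(2a,3a;5a,6a)$, with $F_1\equiv y_1y_2$ and $F_2\equiv y_1^3+y_2^2$.
\end{itemize}
For all positive integers $a,b$, each form is realized by a smooth covering.
\end{thmintro}

Table~\ref{table} collects the answers to Question~\ref{question}.

\begin{table}[H]
\begin{tabular}{|c||c|c|c|}
\hline
Degree & Condition & Number of equations & Reference\\ \hline\hline
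$d=2$ & none & $m=1$ & classical\\ \hline
$d=3$ & $n\geq 4$ & $m=1$ & \cite{Laz}\\ \hline
$d=4$ & $n\geq 10$ & $m\leq 2$ & Theorem~\ref{E}\\ \hline
$d=5$ & $n\geq 12$ & $m\leq 2$ & Theorem~\ref{E}\\ \hline
any $d$ & $n\geq 2d\log_2d$ & $m\leq\log_2d$ & Theorem~\ref{A}\\ \hline
\end{tabular}
\vspace{3pt}
\caption{Ranges in which smooth coverings are weighted complete intersections}
\label{table}
\end{table}

Section 2 gathers what we need on finite complete intersection algebras and on sheaves on projective space. Section 3 proves the splitting criterion and then Theorem~\ref{C}, Theorem~\ref{A} and Corollary~\ref{B}. Section 4 constructs smooth coverings of every possible type and treats degree four and five.

\section{Preliminaries and earlier results}

We begin with the fibers. A \textit{finite complete intersection} is a finite product of finite-dimensional local algebras of the form
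\begin{equation}\label{local}
A=\CC[[y_1,\ldots,y_m]]/(g_1,\ldots,g_m),\qquad g_j\in(y_1,\ldots,y_m)^2.
\end{equation}
Every fiber algebra $A_p$ of an lci covering is a finite complete intersection. Indeed, its local factors are quotients of local rings of $X$ by regular sequences.

For $A$ as in \eqref{local}, the Jacobian matrix of the $g_j$ gives an exact sequence
\begin{equation}\label{jacobian}
0\longrightarrow\Der(A)\longrightarrow A^m\longrightarrow A^m\longrightarrow T^1(A)\longrightarrow 0.
\end{equation}
The last term controls the deformations of $A$.

\begin{theorem}[{see \cite[Chapter 6]{Loo}}]\label{versal}
Let $A$ be as in \eqref{local}. Then $\Spec A$ has a semiuniversal deformation with base $(T^1(A),0)$. In particular, every flat deformation of $\Spec A$ over an analytic germ $(B,p)$ is pulled back from it by a holomorphic map $(B,p)\to(T^1(A),0)$.
\end{theorem}

For a product of local algebras, we let $T^1(A)$ be the direct sum over the factors.

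\begin{lemma}\label{dimension}
If $A$ is a finite complete intersection of length $d$, then
\[
\dim\Aut(A)=\dim\Der(A)=\dim T^1(A)\leq(d-1)\log_2d.
\]
If $A$ is local of embedding dimension $m$, then $2^m\leq d$ and $\dim\Aut(A)\leq m(d-1)$.
\end{lemma}

\begin{proof}
The first equality holds for every finite-dimensional $\CC$-algebra, because $\Der(A)$ is the Lie algebra of $\Aut(A)$. The second follows from \eqref{jacobian}. Suppose $A$ is as in \eqref{local}. Its length is the intersection multiplicity of $m$ hypersurfaces of multiplicity at least two, so $d\geq 2^m$. An automorphism is determined by the images of the $y_i$, which lie in the maximal ideal, so $\dim\Aut(A)\leq m(d-1)$. Summing over the local factors gives the general bound.
\end{proof}

The next statement was conjectured by Halperin. Kraft and Procesi \cite{KP} proved it for homogeneous equations. Schulze \cite{Sch}, building on work of Kempf \cite{Kem}, proved it for local algebras; see also Perepechko \cite{Per}. As it is the main input of our argument, we include a short proof.

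\begin{theorem}[\cite{Sch,Per}]\label{solvable}
If $A$ is a finite complete intersection, then the identity component $\Aut(A)^\circ$ is solvable.
\end{theorem}

\begin{proof}
By the Levi decomposition, it suffices to show that every algebraic action of $\SL_2$ on $A$ is trivial. Such an action preserves the local factors, so assume that $A$ is local, with maximal ideal $\fm$.

Choose an $\SL_2$-submodule $U^*\subseteq\fm$ complementary to $\fm^2$. Let $I$ be the kernel of the surjection $\Sym(U^*)\to A$, and let $\fn$ be the ideal generated by $U^*$. Choose a submodule $V^*\subseteq I$ mapping isomorphically onto $I/\fn I$. It defines an equivariant polynomial map $g:U\to V$ without constant or linear terms, and $0$ is isolated in $g^{-1}(0)$. Since $A$ is a complete intersection, $\dim U=\dim V$.

If $g$ maps a linear subspace $U'$ into a linear subspace $V'$, then $\dim U'\leq\dim V'$, because $0$ is isolated in its fiber. Let subscripts denote weights for the diagonal torus. The map $g$ sends $U_0$ into $V_0$. For $w\geq 1$ it sends $U_{\geq w}$ into $V_{\geq 2w}$ and $U_{\leq -w}$ into $V_{\leq -2w}$. Hence
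\[
\dim U_{\geq 1}\leq\dim V_{\geq 2},\qquad \dim U_0\leq\dim V_0,\qquad \dim U_{\leq -1}\leq\dim V_{\leq -2}.
\]
As $\dim U=\dim V$, these are equalities and $V_1=0$.

The map $g$ also preserves vectors fixed by the upper unipotent subgroup. In any $\SL_2$-module $W$ these form a space of dimension $\dim W_0+\dim W_1$. Therefore $U_1=0$. Now $U_{\geq 1}=U_{\geq 2}$ is sent into $V_{\geq 4}$, so $\dim V_{\geq 2}\leq\dim V_{\geq 4}$ and $V_2=0$. A module without the weights $1$ and $2$ is trivial. Thus $V_{\geq 2}=0$, whence $U_{\geq 1}=0$. So $\SL_2$ acts trivially on $U$, and hence on $A$.
\end{proof}

We also use the following consequence of the connectedness theorem.

\begin{theorem}[Fulton--Hansen \cite{FH}]\label{FH}
Let $Y$ be an irreducible complete variety with $2\dim Y>n$. Then every unramified morphism $Y\to\PP^n$ is a closed embedding.
\end{theorem}

In particular, let $Z\subseteq\PP^n$ be an irreducible closed subvariety with $2\dim Z>n$. Then every finite \'etale covering of $Z$ has a section, since each of its irreducible components maps isomorphically onto $Z$.

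Finally, we recall two results on sheaves on $\PP^n$, $n\geq 2$. We identify $c_1$ and $\ch_2$ with rational numbers by means of $h$ and $h^2$. Stability always means slope stability.

\begin{theorem}[Bogomolov \cite{Bog}, Bando--Siu \cite{BS}]\label{bogomolov}
A stable reflexive sheaf $\cG$ of rank $r$ on $\PP^n$ satisfies $2\ch_2(\cG)\leq c_1(\cG)^2/r$. If equality holds, then $\cG$ is a projectively flat vector bundle.
\end{theorem}

Since $\PP^n$ is simply connected, a projectively flat bundle on it is a direct sum of copies of one line bundle. So in the case of equality, the stable sheaf $\cG$ is a line bundle.

\begin{theorem}[{Horrocks, see \cite[Chapter I, \S 2.3]{OSS}}]\label{horrocks}
A vector bundle on $\PP^n$ splits if its restriction to some plane splits.
\end{theorem}

\section{Structure of coverings of small degree}

First, we prove the splitting criterion. In the four lemmas of this section, $Z\subseteq\PP^n$ is an irreducible closed subvariety of dimension $z\geq 1$ and degree $\delta$.

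A nonzero section of a line bundle $L$ on $Z$ vanishes on an effective Cartier divisor. Hence $\lambda(L)\geq 0$, with equality only if the section vanishes nowhere. Now let $\cW$ be a bundle on $Z$ having a flag with slopes $w_1\geq\cdots\geq w_r$. Then $\bigwedge^j\cW$ has a flag whose slopes are the sums of $j$ of the $w_i$. Therefore, for a line bundle $M$ on $Z$,
\begin{equation}\label{wedge}
\Hom\bigl(M,\textstyle\bigwedge^j\cW\bigr)\neq 0\quad\Longrightarrow\quad\lambda(M)\leq w_1+\cdots+w_j.
\end{equation}

The first lemma is a numerical form of Barth's theorem which needs no hypothesis on singularities. Like Hartshorne's proof of that theorem \cite{Har}, it uses the self-intersection of $Z$.

\begin{lemma}\label{barth}
If $2z\geq n+2$, then every line bundle $L$ on $Z$ satisfies $(L^2\cdot h^{z-2})=\lambda(L)^2\delta$.
\end{lemma}

\begin{proof}
Put $c=n-z$, and let $\Delta^!$ be the refined Gysin map of the diagonal $\Delta:\PP^n\to\PP^n\times\PP^n$. It commutes with proper push-forward and with Chern classes \cite[Chapter 6]{Ful}. Both $Z\times Z$ and $Z\times\PP^n$ have preimage $Z$ under $\Delta$, and $\Delta^![Z\times\PP^n]=[Z]$. In the Chow group of $Z\times\PP^n$ we have $[Z\times Z]=\delta\,\mathrm{pr}_2^*h^c\cap[Z\times\PP^n]$. Hence
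\[
\Delta^![Z\times Z]=\delta\,h^c\cap[Z]
\]
in the Chow group of $Z$. Let $\alpha=c_1(L)\cap[Z]$. Then
\[
\Delta^!(\alpha\times\alpha)=c_1(L)^2\cap\Delta^![Z\times Z]=\delta\,c_1(L)^2h^c\cap[Z].
\]
This class has dimension $2z-2-n\geq 0$. Push it forward to $\PP^n$ and take degrees. As $\alpha$ has degree $\lambda(L)\delta$, B\'ezout's theorem shows that the left side has degree $\lambda(L)^2\delta^2$. The right side has degree $\delta\,(L^2\cdot h^{z-2})$.
\end{proof}

The second lemma says that a flag on $Z$ limits the instability of a bundle on all of $\PP^n$.

\begin{lemma}\label{subsheaf}
Let $\cE$ be a vector bundle on $\PP^n$ such that $\cE|_Z$ has a flag with slopes $\lambda_1\geq\cdots\geq\lambda_r$. Then every subsheaf $\cF\subseteq\cE$ of rank $j$ satisfies $c_1(\cF)\leq\lambda_1+\cdots+\lambda_j$.
\end{lemma}

\begin{proof}
Put $e=c_1(\cF)$ and $\cE'=(\bigwedge^j\cE)(-e)$. The determinant of $\cF$ gives a nonzero section $s$ of $\cE'$. Let $\nu\geq 0$ be the smallest order of vanishing of $s$ at a point of $Z$. The $(\nu-1)$-jet of $s$ vanishes at every point of the reduced scheme $Z$. Hence the $\nu$-jet of $s$ restricts to a nonzero section of $(\Sym^\nu\Omega_{\PP^n}\otimes\cE')|_Z$.

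By the Euler sequence, $\Sym^\nu\Omega_{\PP^n}$ is a subbundle of a direct sum of copies of $\cO(-\nu)$. We obtain a nonzero map $\cO_Z(e+\nu)\to\bigwedge^j\cE|_Z$. By \eqref{wedge}, $e+\nu\leq\lambda_1+\cdots+\lambda_j$.
\end{proof}

Bogomolov's inequality goes in the opposite direction, and the two together force splitting.

\begin{thmD}
Let $\cE$ be a vector bundle on $\PP^n$, and let $Z\subseteq\PP^n$ be an irreducible closed subvariety with $2\dim Z\geq n+2$. If $\cE|_Z$ has a flag with slopes $\lambda_1,\ldots,\lambda_r$, then the $\lambda_i$ are integers and $\cE\cong\bigoplus_i\cO_{\PP^n}(\lambda_i)$.
\end{thmD}

\begin{proof}
Number the quotients $L_i$ of the flag so that $\lambda_i=\lambda(L_i)$ and $\lambda_1\geq\cdots\geq\lambda_r$. On $Z$ we have $c_1(\cE|_Z)=\sum c_1(L_i)$ and $2\ch_2(\cE|_Z)=\sum c_1(L_i)^2$. By Lemma~\ref{barth},
\begin{equation}\label{chern}
c_1(\cE)=\sum_i\lambda_i,\qquad 2\ch_2(\cE)=\sum_i\lambda_i^2.
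\end{equation}

Refine the Harder--Narasimhan filtration of $\cE$ to a filtration whose quotients $\cG_1,\ldots,\cG_s$ are torsion-free and stable. List the number $c_1(\cG_t)/\rank\cG_t$ exactly $\rank\cG_t$ times, for each $t$, to get a sequence $\mu_1\geq\cdots\geq\mu_r$. Put $D_j=\sum_{i\leq j}(\lambda_i-\mu_i)$. Then $D_r=0$ by \eqref{chern}. If $\mu_j>\mu_{j+1}$, then some term of the filtration has rank $j$ and first Chern class $\mu_1+\cdots+\mu_j$, so $D_j\geq 0$ by Lemma~\ref{subsheaf}. Summation by parts gives
\begin{equation}\label{lower}
\sum_i\lambda_i^2-\sum_i\mu_i^2=\sum_i(\lambda_i-\mu_i)^2+2\sum_{j<r}(\mu_j-\mu_{j+1})D_j\geq\sum_i(\lambda_i-\mu_i)^2.
\end{equation}

On the other hand, the reflexive hull $\cG_t^{**}$ is stable, with the same rank and first Chern class as $\cG_t$. The difference $\ch_2(\cG_t^{**})-\ch_2(\cG_t)$ is the degree of the codimension two cycle of $\cG_t^{**}/\cG_t$, so it is nonnegative. By \eqref{chern} and Theorem~\ref{bogomolov},
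\begin{equation}\label{upper}
\sum_i\lambda_i^2=\sum_t2\ch_2(\cG_t)\leq\sum_t2\ch_2(\cG_t^{**})\leq\sum_i\mu_i^2.
\end{equation}

Comparing \eqref{lower} and \eqref{upper}, we find that $\lambda_i=\mu_i$ for all $i$, and that equality holds throughout \eqref{upper}. Hence every $\cG_t^{**}$ is a line bundle, so $s=r$ and $\cG_t^{**}\cong\cO(\lambda_t)$. Moreover, $\cG_t=\cG_t^{**}$ outside a closed set of codimension at least three. A general plane $\Pi$ misses these sets, so $\cE|_\Pi$ is an iterated extension of the line bundles $\cO_\Pi(\lambda_t)$. Since $H^1(\Pi,\cO_\Pi(k))=0$ for all $k$, it is their direct sum. Theorem~\ref{horrocks} completes the proof.
\end{proof}

\begin{remark}
The hypothesis cannot be weakened to $2\dim Z\geq n+1$. The tangent bundle of $\PP^3$ does not split, but its restriction to a smooth quadric $Q$ is an extension of $\cO_Q(2,2)$ by $\cO_Q(2,0)\oplus\cO_Q(0,2)$.
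\end{remark}

Theorem~\ref{D} will show that $R_X$ is free over $S$. To identify $R_X/S_+R_X$, we need two more lemmas. Call a bundle on $Z$ \textit{standard} if it is isomorphic to $\bigoplus_i\cO_Z(w_i)$ for some integers $w_i$. Call a flag of such a bundle \textit{tight} if its slopes are the $w_i$.

\begin{lemma}\label{tight}
Let $\cW_1$ be a term of a tight flag of a standard bundle $\cW$. Then $\cW_1$ is a direct summand of $\cW$, and $\cW/\cW_1$ is standard.
\end{lemma}

\begin{proof}
Write $\cW=\bigoplus_i\cO_Z(w_i)$ with $w_1\geq\cdots\geq w_r$. Let $L\subseteq\cW$ be the first term of the flag, and put $w=\lambda(L)$. Let $j$ be the number of indices with $w_i>w$, and put $\cW_+=\bigoplus_{i\leq j}\cO_Z(w_i)$.

Suppose $L\subseteq\cW_+$. Then $j\geq 1$, and $\cW_+/L$ is a subbundle of $\cW/L$ of rank $j-1$. Its determinant has slope
\[
w_1+\cdots+w_j-w>w_1+\cdots+w_{j-1}.
\]
This contradicts \eqref{wedge} for the induced flag of $\cW/L$.

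Hence $L$ has a nonzero projection to some $\cO_Z(w_i)$ with $w_i\leq w$. Then $w_i=w$ and the projection is an isomorphism. So $L$ is a direct summand of $\cW$, and $\cW/L\cong\bigoplus_{k\neq i}\cO_Z(w_k)$. The induced flag of $\cW/L$ is again tight, and the lemma follows by induction on $r$.
\end{proof}

\begin{lemma}\label{vertex}
Let $\varphi:\cW\to\cW'$ be a map of split bundles on $\PP^n$, written as a matrix of homogeneous polynomials. Assume that $\varphi|_Z$ has constant rank $\rho$, and that its kernel and image are terms of tight flags of $\cW|_Z$ and $\cW'|_Z$. Then the value of the matrix at $0\in\CC^{n+1}$ has rank $\rho$.
\end{lemma}

\begin{proof}
Let $\psi$ be a map between direct sums of line bundles $\cO_Z(w)$. Its entries between summands of equal twist are constants. Let $\overline\psi$ be the constant matrix obtained by keeping these entries and replacing all others by zero. There is no nonzero map $\cO_Z(w)\to\cO_Z(w')$ for $w'<w$, so $\psi\mapsto\overline\psi$ respects composition. Clearly $\overline{\varphi|_Z}=\varphi(0)$.

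Let $\cI$ be the image of $\varphi|_Z$, and factor $\varphi|_Z=\iota\circ\pi$ through $\cI$. By Lemma~\ref{tight}, $\cI$ is standard, $\pi$ has a right inverse, and $\iota$ has a left inverse. Hence $\overline\pi$ is surjective and $\overline\iota$ is injective. So $\varphi(0)=\overline\iota\,\overline\pi$ has rank $\rank\cI=\rho$.
\end{proof}

Next, we produce the subvariety to which these results apply.

\begin{proposition}\label{stratum}
Let $f:X\to\PP^n$ be an lci covering with $n>2\tau(f)$. Let $A=A_p$ be a fiber algebra with $\dim\Aut(A)=\tau(f)$, and put $G=\Aut(A)^\circ$. Then there are an irreducible closed subvariety $Z\subseteq\PP^n$ with $\dim Z\geq n-\tau(f)$ and a principal $G$-bundle $P\to Z$ such that
\[
\cA|_Z\cong P\times^GA
\]
as bundles of algebras.
\end{proposition}

\begin{proof}
The group $\GL(A)$ acts on the space $\Hom(A\otimes A,A)$ of multiplication laws on the vector space $A$. Let $O\cong\GL(A)/\Aut(A)$ be the orbit of the given law. Every orbit in $\overline O\setminus O$ has smaller dimension than $O$. Hence
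\begin{equation}\label{boundary}
\text{a law in $\overline O$ whose automorphism group has dimension at most $\tau(f)$ lies in $O$.}
\end{equation}

Let $Z_A=\{q\in\PP^n: A_q\cong A\}$. A trivialization of $\cA$ on an open set $B$ defines a morphism $B\to\Hom(A\otimes A,A)$, and $Z_A\cap B$ is the preimage of $O$. By \eqref{boundary} and the definition of $\tau(f)$, it is also the preimage of $\overline O$. So $Z_A$ is closed.

Apply Theorem~\ref{versal} at each point of $f^{-1}(p)$. We obtain a holomorphic germ $(\PP^n,p)\to(T^1(A),0)$ whose zero fiber is contained in $Z_A$. By Lemma~\ref{dimension}, $\dim T^1(A)=\tau(f)$. Hence $Z_A$ has an irreducible component $Z$ with $\dim Z\geq n-\tau(f)$. We give $Z$ its reduced structure.

The frame bundle of $\cA|_Z$ is reduced, so its equivariant morphism to $\Hom(A\otimes A,A)$ factors through $O$. The preimage $P'$ of the given law is a principal $\Aut(A)$-bundle over $Z$, locally trivial in the \'etale topology, whose associated bundle of algebras is $\cA|_Z$. The morphism $P'/G\to Z$ is finite and \'etale. Since $2\dim Z>n$, it has a section by Theorem~\ref{FH}. Take for $P$ the preimage of this section in $P'$.
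\end{proof}

\begin{thmC}
Let $f:X\to\PP^n$ be an lci covering of degree $d$ with $n\geq 2\tau(f)+2$. Then $f$ is a weighted complete intersection with $m\leq\log_2d$, and $R_X/S_+R_X\cong A_p$ for every point $p$ with $\dim\Aut(A_p)=\tau(f)$.
\end{thmC}

\begin{proof}
Fix such a point $p$, and let $A$, $G$, $Z$ and $P$ be as in Proposition~\ref{stratum}. Note that $2\dim Z\geq n+2$.

We first show that $\cA$ splits. The functor $W\mapsto P\times^GW$, from finite-dimensional $G$-modules to vector bundles on $Z$, is exact and commutes with tensor products and duals. For a character $\chi$ of $G$, let $\lambda(\chi)$ be the slope of the associated line bundle. This is additive in $\chi$. By Theorem~\ref{solvable} and the Lie--Kolchin theorem, the composition factors of any $G$-module $W$ are characters. Thus every composition series of $W$ gives a flag of $P\times^GW$. By the Jordan--H\"older theorem, the slopes of this flag do not depend on the series.

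Let $\chi_1,\ldots,\chi_d$ be the composition factors of $A$, and put $\lambda_i=\lambda(\chi_i)$. Theorem~\ref{D} gives
\[
\cA\cong\bigoplus_{i=1}^d\cO_{\PP^n}(\lambda_i).
\]
Since $X$ is integral, $H^0(\cA(t))=0$ for $t<0$ and $H^0(\cA)=\CC$. Hence $R_X\cong\bigoplus_iS(\lambda_i)$ is free over $S$, and its degree zero part is $\CC$.

Next, we identify $R_X/S_+R_X$. For $v\in\CC^{n+1}$, put $R(v)=R_X\otimes_S\CC(v)$. Then $R(v)\cong A_{[v]}$ for $v\neq 0$, and $R(0)=R_X/S_+R_X$. Consider the map of split bundles
\[
\varphi:\cW=\mathcal{H}om(\cA,\cA)\longrightarrow\cW'=\mathcal{H}om(\cA\otimes\cA,\cA),\qquad
\varphi(D)(s\otimes s')=D(ss')-D(s)s'-sD(s').
\]
In a homogeneous basis of $R_X$ it is a matrix of homogeneous polynomials. The kernel of its value at any $v\in\CC^{n+1}$ is $\Der(R(v))$.

The restriction $\varphi|_Z$ is associated with the map of $G$-modules $\Hom(A,A)\to\Hom(A\otimes A,A)$ given by the same formula. So it has constant rank $d^2-\tau(f)$. Choose composition series of these two modules passing through the kernel and the image. Their factors are the characters $\chi_i\chi_j^{-1}$ and $\chi_i\chi_j^{-1}\chi_k^{-1}$. The resulting flags of $\cW|_Z$ and $\cW'|_Z$ have slopes $\lambda_i-\lambda_j$ and $\lambda_i-\lambda_j-\lambda_k$. These are exactly the twists of $\cW$ and $\cW'$, so both flags are tight. Lemma~\ref{vertex} now gives
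\[
\dim\Aut(R(0))=\dim\Der(R(0))=\tau(f).
\]
The structure constants of $R(v)$ are polynomials in $v$, and $R(v)\cong A$ whenever $[v]\in Z$. Letting such a $v$ tend to $0$, we see that the law of $R(0)$ lies in $\overline O$. By \eqref{boundary}, $R(0)\cong A$.

Finally, we lift the equations. The algebra $R(0)$ is positively graded and local, and we have just seen that it is a complete intersection. Choose a minimal homogeneous presentation
\[
R(0)=\CC[y_1,\ldots,y_m]/(g_1,\ldots,g_m).
\]
By Lemma~\ref{dimension}, $m\leq\log_2d$. Lift the $y_i$ to homogeneous elements of $R_X$. By the graded Nakayama lemma, $S[y_1,\ldots,y_m]\to R_X$ is surjective. Let $J$ be its kernel. Since $R_X$ is flat over $S$, we have $J/S_+J=(g_1,\ldots,g_m)\subseteq\CC[y_1,\ldots,y_m]$. By Nakayama's lemma again, $J$ is generated by homogeneous lifts $F_1,\ldots,F_m$ of the $g_j$.
\end{proof}

\begin{thmA}
Let $f:X\to\PP^n$ be an lci covering of degree $d$. If $n\geq 2d\log_2d$, then $f$ is a weighted complete intersection with $m\leq\log_2d$. In particular, $f_*\cO_X$ splits.
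\end{thmA}

\begin{proof}
By Lemma~\ref{dimension} and $d\geq 2$, we have $2\tau(f)+2\leq 2(d-1)\log_2d+2\leq 2d\log_2d$. So Theorem~\ref{C} applies.
\end{proof}

\begin{remark}
Suppose that $X$ is smooth and that the differential of $f$ has corank at most $k$ everywhere. The local factors of the fibers then have embedding dimension at most $k$, so $\tau(f)\leq k(d-1)$ by Lemma~\ref{dimension}. Hence the conclusion holds in the linear range $n\geq 2k(d-1)+2$.
\end{remark}

For smooth coverings, the equations give the following consequences.

\begin{corB}
Let $f:X\to\PP^n$ be a smooth covering of degree $d$ with $n\geq 2d\log_2d$. Then the following hold.
\begin{itemize}
\item[\textnormal{(i)}] $H^i(X,f^*\cO_{\PP^n}(t))=0$ for $0<i<n$ and all $t$.
\item[\textnormal{(ii)}] $f_*:\pi_i(X)\to\pi_i(\PP^n)$ is bijective for $i\leq n-1$.
\item[\textnormal{(iii)}] For every $N>n$, the covering $f$ is the restriction of a smooth covering of $\PP^N$.
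\end{itemize}
\end{corB}

\begin{proof}
Statement (i) holds because $f$ is finite and $\cA$ splits.

For (ii), let $X^*$ be the complement of the vertex in $\Spec R_X$. It is the pull-back to $X$ of the $\CC^*$-bundle $\CC^{n+1}\setminus\{0\}\to\PP^n$, so it is smooth. By Theorem~\ref{A}, the vertex is an isolated complete intersection singularity of dimension $n+1$. Hamm \cite{Hamm} proved that the link of such a singularity is $(n-1)$-connected, and the link is homotopy equivalent to $X^*$. Comparing the homotopy sequences of the two $\CC^*$-bundles gives (ii).

For (iii), it suffices to extend a smooth weighted complete intersection covering of $\PP^n$ to one of $\PP^{n+1}$. For general $t_1,\ldots,t_m\in\CC$, put
\[
R'=S[x_{n+1}][y_1,\ldots,y_m]/(F_1-t_1x_{n+1}^{b_1},\ldots,F_m-t_mx_{n+1}^{b_m}).
\]
This ring is finite over $S[x_{n+1}]$. It is therefore a complete intersection, free of rank $d$ over $S[x_{n+1}]$. Its spectrum is smooth where $x_{n+1}\neq 0$, by homogeneity and generic smoothness of $(F_1,\ldots,F_m):\CC^{n+1+m}\to\CC^m$. It is also smooth at the points other than the vertex where $x_{n+1}=0$, because the Jacobian matrix of the $F_j$ has rank $m$ along $X^*$.

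Away from the vertex some $x_i$ is nonzero, so $\CC^*$ acts freely there and $X'=\Proj R'$ is smooth. It is connected, since $H^0(X',\cO_{X'})=R'_0=\CC$. Thus $X'\to\PP^{n+1}$ is the required covering.
\end{proof}

The next example shows that the dimension has to grow at least linearly with the degree.

\begin{example}[$n=d$, but not a weighted complete intersection]\label{segre}
Multiplication of binary forms of degrees $1$ and $d-1$ defines a smooth covering $\PP^1\times\PP^{d-1}\to\PP^d$ of degree $d$. The proof of Corollary~\ref{B}(ii) applies to every smooth weighted complete intersection covering. Since $\pi_2(\PP^1\times\PP^{d-1})=\mathbb{Z}^2$, this covering is not a weighted complete intersection when $d\geq 3$.
\end{example}

\begin{remark}
The complete intersection property of the fibers is essential to the proof. Any vector bundle $\cE$ of rank $r$ gives a finite flat algebra $\cO\oplus\cE$ with $\cE^2=0$. Its fibers have automorphism group $\GL_r$, which is not solvable for $r\geq 2$. In particular, our argument does not show that all bundles of small rank on $\PP^n$ split, and it does not prove Hartshorne's conjecture for subvarieties.
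\end{remark}

\section{Coverings of degree four and five}

Theorem~\ref{C} attaches to a covering of small degree the positively graded complete intersection $R_X/S_+R_X$. We first check that every such algebra occurs.

\begin{proposition}\label{existence}
Let $A=\CC[y_1,\ldots,y_m]/(g_1,\ldots,g_m)$ have finite length $d\geq 2$, where the $y_i$ have positive degrees and $g_j$ is homogeneous of degree $b_j$. Let $n\geq 1$, and let $s_j\in S$ be general forms of degree $b_j$. Put
\[
R=S[y_1,\ldots,y_m]/(g_1-s_1,\ldots,g_m-s_m).
\]
Then $X=\Proj R\to\PP^n$ is a smooth covering of degree $d$, with $R_X=R$ and $R_X/S_+R_X=A$.
\end{proposition}

\begin{proof}
As $R/S_+R=A$, the ring $R$ is a complete intersection, free of rank $d$ over $S$. Hence $H^0(X,f^*\cO_{\PP^n}(t))=R_t$ for all $t$, where $f:X\to\PP^n$ is the projection. In particular, $X$ is connected.

The map $(x,y,s)\mapsto(g_j(y)-s_j(x))_j$ is a submersion where $x\neq 0$, as one sees by varying the forms $s_j$. By generic smoothness, $\Spec R$ is smooth away from the vertex for general $s$. The group $\CC^*$ acts freely there, so $X$ is smooth.
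\end{proof}

It remains to list the algebras of small length and their gradings.

\begin{lemma}\label{small}
A local finite complete intersection of length $\ell\leq 5$ is isomorphic to one of the following.
\begin{itemize}
\item[\textnormal{(1)}] $\CC[u]/(u^\ell)$, whose automorphism group has dimension $\ell-1$.
\item[\textnormal{(2)}] $\CC[u,v]/(u^2,v^2)$, of length $4$, whose automorphism group has dimension $4$.
\item[\textnormal{(3)}] $\CC[u,v]/(uv,u^3+v^2)$, of length $5$, whose automorphism group has dimension $5$.
\end{itemize}
Given a grading of one of these algebras, the displayed generators are homogeneous after applying an automorphism. In case \textnormal{(3)}, their degrees are then $(2a,3a)$ for an integer $a$.
\end{lemma}

\begin{proof}
The embedding dimension is at most two by Lemma~\ref{dimension}. The list then follows from the classification of algebras of small length (see \cite{Poo}): the only Gorenstein local algebras of embedding dimension two and length at most five are (2) and (3).

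In case (1), a derivation may send $u$ to any element of the maximal ideal. In case (2), the conditions on a derivation $D$ are $D(u)\in\langle u,uv\rangle$ and $D(v)\in\langle v,uv\rangle$. In case (3), write
\[
D(u)=\alpha_1u+\alpha_2v+\alpha_3u^2+\alpha_4u^3,\qquad D(v)=\beta_1u+\beta_2v+\beta_3u^2+\beta_4u^3.
\]
The two relations impose $\beta_1=0$, $\beta_3=\alpha_2$ and $3\alpha_1=2\beta_2$. This gives the stated dimensions.

A grading is a homomorphism from $\CC^*$ to the automorphism group, so it is conjugate into any given maximal torus. A torus of automorphisms acts faithfully on $\fm/\fm^2$, so its dimension is at most the embedding dimension. In cases (1) and (2), the torus which scales the generators is therefore maximal. In case (3), a two-dimensional torus would make the ideal monomial in suitable coordinates. Being a complete intersection, it would be $(u^i,v^j)$ with $i,j\geq 2$ and $ij=5$, which is impossible. So the torus $(u,v)\mapsto(t^2u,t^3v)$ is maximal.
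\end{proof}

\begin{thmE}
Let $f:X\to\PP^n$ be an lci covering of degree $d\in\{4,5\}$ with $n\geq 2d+2$. Then $f$ is a weighted complete intersection of one of the following forms, where congruences are modulo $S_+$.
\begin{itemize}
\item[\textnormal{(1)}] Type $(a;da)$, with $F_1\equiv y_1^d$.
\item[\textnormal{(2)}] $d=4$ and type $(a,b;2a,2b)$, with $F_1\equiv y_1^2$ and $F_2\equiv y_2^2$.
\item[\textnormal{(3)}] $d=5$ and type $(2a,3a;5a,6a)$, with $F_1\equiv y_1y_2$ and $F_2\equiv y_1^3+y_2^2$.
\end{itemize}
For all positive integers $a,b$, each form is realized by a smooth covering.
\end{thmE}

\begin{proof}
By Lemma~\ref{small}, the automorphism group of each local factor of a fiber has dimension at most its length. So $\tau(f)\leq d$, and Theorem~\ref{C} applies. The algebra $R_X/S_+R_X$ is then a positively graded local complete intersection of length $d$. By Lemma~\ref{small}, it has one of the three homogeneous presentations in the statement. The last paragraph of the proof of Theorem~\ref{C} lifts this presentation to $R_X$. The existence assertion follows from Proposition~\ref{existence}.
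\end{proof}

\begin{thebibliography}{BVdV74}

\bibitem[Ame03]{Ame} E. Amerik, \emph{On endomorphisms of projective bundles}, Manuscripta Math. \textbf{111} (2003), 17--28.

\bibitem[Bar70]{Barth} W. Barth, \emph{Transplanting cohomology classes in complex-projective space}, Amer. J. Math. \textbf{92} (1970), 951--967.

\bibitem[BEL91]{BEL} A. Bertram, L. Ein, and R. Lazarsfeld, \emph{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc. \textbf{4} (1991), 587--602.

\bibitem[Bog79]{Bog} F. A. Bogomolov, \emph{Holomorphic tensors and vector bundles on projective varieties}, Math. USSR-Izv. \textbf{13} (1979), 499--555.

\bibitem[BS94]{BS} S. Bando and Y.-T. Siu, \emph{Stable sheaves and Einstein--Hermitian metrics}, Geometry and analysis on complex manifolds, World Scientific, 1994, pp.~39--50.

\bibitem[BVdV74]{BV} W. Barth and A. Van de Ven, \emph{A decomposability criterion for algebraic $2$-bundles on projective spaces}, Invent. Math. \textbf{25} (1974), 91--106.

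\bibitem[Cas96]{Cas} G. Casnati, \emph{Covers of algebraic varieties II. Covers of degree $5$ and construction of surfaces}, J. Algebraic Geom. \textbf{5} (1996), 461--477.

\bibitem[CE96]{CE} G. Casnati and T. Ekedahl, \emph{Covers of algebraic varieties I. A general structure theorem, covers of degree $3,4$ and Enriques surfaces}, J. Algebraic Geom. \textbf{5} (1996), 439--460.

\bibitem[FH79]{FH} W. Fulton and J. Hansen, \emph{A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings}, Ann. of Math. (2) \textbf{110} (1979), 159--166.

\bibitem[Fuj88]{Fuj} T. Fujita, \emph{Triple covers by smooth manifolds}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{35} (1988), 169--175.

\bibitem[Ful98]{Ful} W. Fulton, \emph{Intersection theory}, second ed., Springer, 1998.

\bibitem[GL80]{GL} T. Gaffney and R. Lazarsfeld, \emph{On the ramification of branched coverings of $\PP^n$}, Invent. Math. \textbf{59} (1980), 53--58.

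\bibitem[Hal]{Hal} M. Halic, \emph{Vector bundles on projective varieties which split along $q$-ample subvarieties}, preprint.

\bibitem[Ham71]{Hamm} H. Hamm, \emph{Lokale topologische Eigenschaften komplexer R\"aume}, Math. Ann. \textbf{191} (1971), 235--252.

\bibitem[Har74]{Har} R. Hartshorne, \emph{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. \textbf{80} (1974), 1017--1032.

\bibitem[Kem93]{Kem} G. Kempf, \emph{Jacobians and invariants}, Invent. Math. \textbf{112} (1993), 315--321.

\bibitem[KP87]{KP} H. Kraft and C. Procesi, \emph{Graded morphisms of $G$-modules}, Ann. Inst. Fourier (Grenoble) \textbf{37} (1987), no.~4, 161--166.

\bibitem[Laz80]{Laz} R. Lazarsfeld, \emph{A Barth-type theorem for branched coverings of projective space}, Math. Ann. \textbf{249} (1980), 153--162.

\bibitem[Loo84]{Loo} E. J. N. Looijenga, \emph{Isolated singular points on complete intersections}, London Math. Soc. Lecture Note Ser., vol.~77, Cambridge University Press, 1984.

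\bibitem[OSS80]{OSS} C. Okonek, M. Schneider, and H. Spindler, \emph{Vector bundles on complex projective spaces}, Progress in Mathematics, vol.~3, Birkh\"auser, 1980.

\bibitem[Per14]{Per} A. Perepechko, \emph{On solvability of the automorphism group of a finite-dimensional algebra}, J. Algebra \textbf{403} (2014), 445--458.

\bibitem[Poo08]{Poo} B. Poonen, \emph{Isomorphism types of commutative algebras of finite rank over an algebraically closed field}, Computational arithmetic geometry, Contemp. Math., vol.~463, Amer. Math. Soc., 2008, pp.~111--120.

\bibitem[Sat77]{Sato} E. Sato, \emph{On the decomposability of infinitely extendable vector bundles on projective spaces and Grassmann varieties}, J. Math. Kyoto Univ. \textbf{17} (1977), 127--150.

\bibitem[Sch10]{Sch} M. Schulze, \emph{A solvability criterion for the Lie algebra of derivations of a fat point}, J. Algebra \textbf{323} (2010), 2916--2921.

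\bibitem[Tyu76]{Tyu} A. N. Tyurin, \emph{Vector bundles of finite rank over infinite varieties}, Math. USSR-Izv. \textbf{10} (1976), 1187--1204.

\end{thebibliography}

\end{document}
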